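\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lm}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[theorem]{Definition}

\newcommand\dom{\operatorname{dom}}
\newcommand\ran{\operatorname{ran}}
\newcommand\pr[2]{\langle #1,#2\rangle}
\newcommand\Z{\mathbb Z}
\newcommand\F{\mathbb F}
\newcommand\LL{\mathfrak L}

\begin{document}

\title[Free linear and free Arguesian lattices]{The word problem for free linear and free Arguesian lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A lattice is \textit{linear} if it can be represented by pairwise permuting equivalence relations. Linear lattices are Arguesian, and Arguesian lattices are modular. Freese proved that the word problem for free modular lattices is unsolvable. The identities of subgroup lattices of abelian groups, on the other hand, are decidable. The linear and the Arguesian lattices lie between these two cases.

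We prove that the word problems for free linear lattices and for free Arguesian lattices are unsolvable, already for nine generators. The same holds in every variety between the two classes. As in the coset relation algebras of Andr\'eka and Givant, the main example consists of groups that are left intact but are connected in a distorted way. Desargues' theorem is used here to encode the relations of a finitely presented group in a lattice identity.
\end{abstract}
\maketitle

\section{Introduction}

A lattice is called \textit{linear}, or \textit{of type} 1, if it is isomorphic to a lattice of equivalence relations in which meet is intersection and join is relational composition. Subspace lattices and lattices of normal subgroups are examples. J\'onsson \cite{j53}, \cite{j54} showed that linear lattices are modular and satisfy a lattice form of Desargues' theorem. The lattices with these two properties form a finitely based variety, the variety of \textit{Arguesian} lattices. Haiman \cite{h91} proved that not all of them are linear. The \textit{word problem} for the free lattices of a class asks for an algorithm that decides whether a given identity holds in the class.

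This problem is solvable for the class of all lattices (Whitman \cite{wh}) and for the class of subgroup lattices of abelian groups (Herrmann and Huhn \cite{hh}, Hutchinson and Cz\'edli \cite{hc}). For modular lattices it is unsolvable. This was proved by Freese \cite{f80} for five generators and by Herrmann \cite{he83} for four. Freese's proof uses geometries of different characteristics glued along an interval of length two, and such a gluing is not Arguesian. The earlier unsolvability theorems of Hutchinson \cite{hu} and Lipshitz \cite{li} do apply to linear lattices, but they concern finitely presented lattices rather than free ones. Haiman \cite{h85} developed a proof theory for linear lattices, which was continued by Finberg, Mainetti, and Rota \cite{fmr}. It enumerates the valid identities but does not decide them. To our knowledge, the word problems for free linear and free Arguesian lattices have remained open since then. See \cite{wo} for a survey of the two classes, and \cite{fl}, \cite{he25} for recent work on them.

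In this paper both problems are shown to be unsolvable. We fix a finitely presented group with unsolvable word problem, and attach to each word $w$ a lattice identity in nine variables. If $w=1$ in the group, the identity holds in every Arguesian lattice. If $w\ne1$, it fails in one fixed linear lattice.

Our example resembles one of Andr\'eka and Givant \cite{ag}. They take copies of $\Z_2\times\Z_2\times\Z_2$, connect them along quotients, and shift one of the connections while leaving the groups unchanged. An argument with five points, which has the same shape as the proof of Desargues' theorem for permuting equivalence relations, shows that the result has no representation. We connect the subgroup lattice of $\Z_2\times\Z_2\times\Z_2$ to a vector space over a skew field of characteristic five, by means of a bijection that is not additive. The connection has only one dimension, and this time a representation does exist. Desargues' theorem serves a different purpose here. It restricts every connection of this kind in every Arguesian lattice, and it forces certain term-definable operators to leave all elements of the connecting interval invariant. In the example these operators are square roots of $-3$, and they need not commute with one another.

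Several ingredients are known, and are not claimed here. Coordinates are due to von Neumann \cite{vn}, the projectivity of frames to Huhn \cite{huhn}, and the gluing of two lattices along an interval to Hall and Dilworth \cite{hd}. From Freese \cite{f79}, \cite{f80} we take the reduction of frames, the use of two characteristics, and the plan of imposing group relations on elements that survive all reductions. Unsolvability was first transferred from groups to skew fields by Macintyre \cite{mac}. The new step is the construction of non-commuting elements of Freese's kind inside Arguesian lattices (Theorems~\ref{T:compare} and~\ref{T:stable}).

The second section reviews frames and their reductions. The third develops a small calculus of linear forms in a modular lattice. The fourth applies Desargues' theorem to two linked frames. The linear lattice is constructed in the fifth section, and the unsolvability theorem is proved in the sixth. Background on lattices and on skew fields can be found in Gr\"atzer \cite{gr} and Cohn \cite{c95}.

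\section{Frames}

All lattices in this paper are modular. Elements $a_0,\dots,a_n$ are \textit{independent over} $o$ if $a_i\wedge\bigvee_{j\ne i}a_j=o$ for each $i$. The following standard facts will be used, often without comment.
\begin{enumerate}
\item[(M1)] If $x\wedge y=o$, then $b\mapsto b\vee y$ is an isomorphism from the interval $[o,x]$ onto $[y,x\vee y]$, with inverse $b\mapsto b\wedge x$.
\item[(M2)] Two comparable complements of the same element in an interval are equal.
\item[(M3)] If $a_0,\dots,a_n$ are independent over $o$, then $(v_0,\dots,v_n)\mapsto v_0\vee\dots\vee v_n$ is a lattice embedding of the product of the intervals $[o,a_i]$.
\end{enumerate}
The elements in the range of the embedding in (M3) are said to be \textit{split}.

\begin{df}
Let $n\ge2$. A \textit{pre-frame} of order $n+1$ with \textit{bottom} $o$ is a system
\[\Phi=(a_0,\dots,a_n,c_1,\dots,c_n)\]
in which $a_0,\dots,a_n$ are independent over $o$, and $c_j\in[o,a_0\vee a_j]$ for $j\ge1$. It is a \textit{frame} if it satisfies, for each $j\ge1$, the \textit{meet conditions} and the \textit{join conditions}
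\[c_j\wedge a_0=c_j\wedge a_j=o\qquad\text{and}\qquad c_j\vee a_0=c_j\vee a_j=a_0\vee a_j.\]
\end{df}

Independent vectors $e_0,\dots,e_n$ in a left vector space over a skew field $D$ determine the \textit{standard frame}, with $a_i=De_i$ and $c_j=D(e_0-e_j)$.

In any pre-frame, an element $s$ of $[o,a_0\vee a_j]$ can be thought of as a relation from $a_0$ to $a_j$. The \textit{image} of an element $b$ of $[o,a_0]$ under $s$ is
\[s[b]=(s\vee b)\wedge a_j.\]
Two applications of the modular law give
\begin{equation*}\tag{$*$}
(s\wedge(b\vee a_j))\vee b=(s\vee b)\wedge(b\vee a_j)=b\vee s[b].
\end{equation*}

\begin{lm}\label{L:split}
In a pre-frame, let $s\in[o,a_0\vee a_j]$, and let $V=v_0\vee\dots\vee v_n$ be split.
\begin{enumerate}
\item[(i)] If $s[v_0]\le v_j$, then
\[s\wedge V=s\wedge(v_0\vee a_j)\qquad\text{and}\qquad(s\wedge V)\vee v_0=v_0\vee s[v_0].\]
If, in addition, $v_0\le s\vee a_j$, then $(s\wedge V)\vee v_j=v_0\vee v_j$.
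\item[(ii)] If $v_0\le b\le a_0$, then $(s\vee b\vee V)\wedge(a_j\vee V)=s[b]\vee V$.
\item[(iii)] If $v_j\le s\vee v_0$ and $s\wedge a_0\le v_0$, then $(s\vee V)\wedge(a_0\vee V)=V$.
\end{enumerate}
\end{lm}

\begin{proof}
By (M3), $V\wedge(a_0\vee a_j)=v_0\vee v_j$. Under the hypothesis of (i), this and $(*)$ give
\[s\wedge V=s\wedge(v_0\vee v_j)\le s\wedge(v_0\vee a_j)\le v_0\vee s[v_0]\le V.\]
The first equation of (i) follows, and the second is then an instance of $(*)$. If also $v_0\le s\vee a_j$, then $(s\wedge V)\vee a_j=(s\vee a_j)\wedge(v_0\vee a_j)=v_0\vee a_j$. Meet both sides with $v_0\vee v_j$ to get the third equation.

The left side of (ii) is $V\vee((s\vee b\vee V)\wedge a_j)$. Since
\[(s\vee b\vee V)\wedge(a_0\vee a_j)=s\vee b\vee v_j,\]
it equals $V\vee((s\vee b\vee v_j)\wedge a_j)=V\vee s[b]$. In the same way, the left side of (iii) is
\[V\vee((s\vee v_0\vee v_j)\wedge a_0)=V\vee((s\vee v_0)\wedge a_0)=V\vee(s\wedge a_0)=V.\qedhere\]
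\end{proof}

For $b$ in $[o,a_0]$, let $\hat b$ be the split element $b\vee c_1[b]\vee\dots\vee c_n[b]$. Write $\Phi\vee\hat b$ and $\Phi\wedge\hat b$ for the systems obtained by joining, respectively meeting, every entry of $\Phi$ with $\hat b$. By (M3) they are pre-frames, with bottoms $\hat b$ and $o$. They are called \textit{reductions} of $\Phi$.

\begin{lm}[Reduction Lemma]\label{L:reduce}
Let $\Phi$ be a pre-frame, and let $u,v\in[o,a_0]$.
\begin{enumerate}
\item[(i)] If $c_j\wedge a_0\le u$ for all $j$, then $\Phi\vee\hat u$ satisfies the meet conditions.
\item[(ii)] If $v\le c_j\vee a_j$ for all $j$, then $\Phi\wedge\hat v$ satisfies the join conditions.
\item[(iii)] The join conditions pass from $\Phi$ to $\Phi\vee\hat u$, and the meet conditions pass from $\Phi$ to $\Phi\wedge\hat v$.
\end{enumerate}
In particular, every reduction of a frame is a frame.
\end{lm}

\begin{proof}
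Take $s=c_j$ in Lemma~\ref{L:split}. Parts (ii) and (iii) of that lemma, with $V=\hat u$ and $b=u$, give (i). Part (i) of that lemma, with $V=\hat v$, gives (ii). Statement (iii) is immediate.
\end{proof}

If $\Phi$ is a frame, the reductions with $u=o$ and with $v=a_0$ leave it unchanged. Say that a construction is \textit{given by terms} if each of its outputs is the value of a fixed lattice term at its inputs.

\begin{lm}[Huhn]\label{L:huhn}
There is a construction, given by terms, that turns any $2n+1$ elements into a frame of order $n+1$, and leaves every such frame unchanged.
\end{lm}

\begin{proof}
Given $x_0,\dots,x_n,y_1,\dots,y_n$, put
\[h_i=\bigvee_{j\ne i}x_j,\qquad a_i=\bigwedge_{j\ne i}h_j,\qquad o=\bigwedge_jh_j,\qquad c_j=(y_j\vee o)\wedge(a_0\vee a_j).\]
This is a pre-frame, because $a_i\wedge h_i=o$, and $a_j\le h_i$ for $j\ne i$. Join it with $\hat u$, where $u=\bigvee_j(c_j\wedge a_0)$. In the resulting pre-frame put $v=a_0\wedge\bigwedge_j(c_j\vee a_j)$, and meet with $\hat v$. The outcome is a frame, by the Reduction Lemma. None of the steps changes a frame.
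\end{proof}

Suppose now that $\Phi$ is a frame of order four. Let $R(\Phi)$ be the set of complements of $a_3$ in $[o,a_0\vee a_3]$. Put $c_{13}=(c_1\vee c_3)\wedge(a_1\vee a_3)$, and define
\[r\cdot s=\bigl(((r\vee c_{13})\wedge(a_0\vee a_1))\vee((s\vee c_1)\wedge(a_1\vee a_3))\bigr)\wedge(a_0\vee a_3).\]
The next theorem is the multiplicative part of von Neumann's construction of a coordinate ring \cite[Part II]{vn}. It does not require the lattice to be complemented; see \cite{art} and \cite{f79}.

\begin{theorem}[von Neumann]\label{T:vn}
For every frame $\Phi$ of order four in a modular lattice, $R(\Phi)$ is a monoid under this product, with identity element $c_3$.
\end{theorem}

For a standard frame over $D$, the elements of $R(\Phi)$ are the subspaces $D(e_0-ge_3)$, and a direct computation gives
\[D(e_0-ge_3)\cdot D(e_0-he_3)=D(e_0-ghe_3).\]
If $w$ is a monoid word in $k$ letters, and $r=(r_1,\dots,r_k)$ is a sequence in $R(\Phi)$, write $w(r)$ for the value of $w$ in $R(\Phi)$. It is the value of a lattice term, computable from $w$, at $r$ and the entries of $\Phi$.

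\begin{df}
Let $u\in[o,a_0]$. An element $s$ of $[o,a_0\vee a_3]$ is \textit{stable modulo} $u$ if $s[b]\le c_3[b\vee u]$ for all $b$ in $[o,a_0]$. It is \textit{stable} if it is stable modulo $o$.
\end{df}

Arbitrary monoid relations can be imposed on stable elements. This is Freese's method, in the form that we shall need.

\begin{theorem}[Presentation Theorem]\label{T:present}
Fix monoid words $w_1,\dots,w_l$ in $k$ letters. There is a construction, given by terms, with the following properties. Its inputs are a frame $\Phi$ of order four, an element $u$ of $[o,a_0]$, and elements $s_1,\dots,s_k$ that are stable modulo $u$. Its outputs are a frame $\Phi^*$ of order four and elements $r_1,\dots,r_k$ of $R(\Phi^*)$.
\begin{enumerate}
\item[(i)] Each $w_j(r)$ is the identity element of $R(\Phi^*)$.
\item[(ii)] If $u=o$, each $s_i$ is in $R(\Phi)$, and $w_j(s)=c_3$ for each $j$, then $\Phi^*=\Phi$ and $r=s$.
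\end{enumerate}
\end{theorem}

\begin{proof}
There are three steps. After each step, the new objects take over the old names.

First, replace $\Phi$ by $\Phi\vee\hat u$, and $s_i$ by $s_i\vee\hat u$. Every element of $[\hat u,a_0\vee\hat u]$ has the form $b\vee\hat u$ with $u\le b\le a_0$. By Lemma~\ref{L:split}(ii), its images in the new frame under $s_i\vee\hat u$ and $c_3\vee\hat u$ are $s_i[b]\vee\hat u$ and $c_3[b]\vee\hat u$. Since $s_i[b]\le c_3[b]$, the new elements are stable.

The other two steps use the following observation.
\begin{equation*}\tag{1}
\parbox{.85\linewidth}{If $s$ is stable and $o\le v\le a_0\wedge(s\vee a_3)$, then $s\wedge\hat v$ is a stable element of $R(\Phi\wedge\hat v)$.}
\end{equation*}
Indeed, $s\wedge a_3=s[o]\le c_3[o]=o$, and Lemma~\ref{L:split}(i) gives $(s\wedge\hat v)\vee c_3[v]=v\vee c_3[v]$. So $s\wedge\hat v$ is in $R(\Phi\wedge\hat v)$. For $b$ in $[o,v]$, the image of $b$ under $c_3\wedge\hat v$ is
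\[((c_3\wedge(v\vee a_3))\vee b)\wedge c_3[v]=(c_3\vee b)\wedge c_3[v]=c_3[b],\]
while its image under $s\wedge\hat v$ is at most $s[b]$. This proves (1).

In the second step, put $v=a_0\wedge\bigwedge_i(s_i\vee a_3)$, and meet $\Phi$ and all the $s_i$ with $\hat v$. By (1), the $s_i$ are now stable elements of $R(\Phi)$.

In the third step, put
\[v=a_0\wedge\bigwedge_j\bigl((w_j(s)\wedge c_3)\vee a_3\bigr),\qquad\Phi^*=\Phi\wedge\hat v,\qquad r_i=s_i\wedge\hat v.\]
Mark the entries of $\Phi^*$ with stars. The $r_i$ are in $R(\Phi^*)$, by (1). Lattice terms are monotone, so $w_j(r)\le w_j(s)$. Also,
\[c_3^*\le c_3\wedge(v\vee a_3)\le c_3\wedge\bigl((w_j(s)\wedge c_3)\vee a_3\bigr)=w_j(s)\wedge c_3.\]
Thus $w_j(r)\vee c_3^*$ is below $w_j(s)$, and therefore meets $a_3^*$ in $o$. It is then a complement of $a_3^*$ in $[o,a_0^*\vee a_3^*]$, and it lies above the two complements $w_j(r)$ and $c_3^*$. By (M2), $w_j(r)=c_3^*$.

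Under the hypotheses of (ii), we have $u=o$ in the first step and $v=a_0$ in the other two, so nothing is changed.
\end{proof}

\section{Forms}

Fix a frame of order at least three, and put $\ell=a_1\vee a_2$. Throughout this section, $t$ ranges over $[o,\ell]$. Notice that $(t\vee b)\wedge a_0=b$ for every $b$ in $[o,a_0]$.

\begin{df}
A \textit{form} is a complement $H$ of $a_0$ in $[o,a_0\vee\ell]$. The \textit{value} of $H$ on $t$ and the \textit{graph} of $H$ over $t$ are
\[H(t)=(t\vee H)\wedge a_0\qquad\text{and}\qquad t^H=H\wedge(t\vee a_0).\]
\end{df}

By (M1), the map $t\mapsto H(t)$ preserves joins, and $H\vee H(t)=H\vee t$. The graph $t^H$ is a complement of $a_0$ in $[o,t\vee a_0]$. Define
\begin{gather*}
X=c_1\vee a_2,\qquad Y=a_1\vee c_2,\qquad P=c_1\vee c_2,\\
d=((X\wedge Y)\vee a_0)\wedge\ell,\qquad M=c_1\vee d.
\end{gather*}
In a standard frame, $d=D(e_1+e_2)$. The elements $X$, $Y$, $P$, $M$ then consist of the vectors $-\lambda e_0+\xi e_1+\eta e_2$ in which $\lambda$ is, respectively,
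\[\xi,\qquad\eta,\qquad\xi+\eta,\qquad\xi-\eta.\]
The value of each on $t$ consists of the corresponding vectors $\lambda e_0$, for $\xi e_1+\eta e_2$ in $t$.

\begin{lm}\label{L:forms}
The elements $X$, $Y$, $P$, $M$ are forms. Moreover,
\[d\vee a_0=(X\wedge Y)\vee a_0,\qquad d\wedge(a_0\vee a_1)=o,\qquad d\vee a_1=\ell.\]
\end{lm}

\begin{proof}
Put $g=X\wedge Y$ and $h=a_0\vee a_1$. The first equation is an instance of the modular law. Since $a_2\wedge h=o$ and $c_2\wedge h=c_2\wedge a_0=o$, we have
\[X\wedge h=P\wedge h=c_1,\qquad Y\wedge h=a_1,\qquad g\wedge h=o.\]
Hence $d\wedge h=\ell\wedge(g\vee a_0)\wedge h=\ell\wedge a_0=o$, and so $M\wedge h=c_1$. All four elements therefore meet $a_0$ in $o$. The join of $a_0$ with each of $X$, $Y$, $P$ is clearly $a_0\vee\ell$. Finally, $g\vee a_1=(X\vee a_1)\wedge Y=Y$, so $d\vee a_1=(Y\vee a_0)\wedge\ell=\ell$. It follows that $M\vee a_0=a_0\vee a_1\vee d=a_0\vee\ell$.
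\end{proof}

The next lemma says that $t$, $t^X$, $t^P$, $t^Y$ behave like the vertices of a parallelogram with sides $X(t)$, $Y(t)$ and diagonals $P(t)$, $M(t)$.

\begin{lm}[Parallelogram Lemma]\label{L:par}
For every $t$ in $[o,\ell]$ the following hold.
\begin{enumerate}
\item[(i)] $t\vee t^H=t\vee H(t)=t^H\vee H(t)$ for every form $H$.
\item[(ii)] $t^P\le t^Y\vee X(t)$ and $t^P\le t^X\vee Y(t)$.
\item[(iii)] $(t^X\vee t^Y)\wedge a_0=M(t)$.
\item[(iv)] $M(t)\le X(t)\vee Y(t)$ and $Y(t)\le X(t)\vee M(t)$.
\item[(v)] $M(t)\le P(t)\vee P(d)$.
\end{enumerate}
\end{lm}

\begin{proof}
By the modular law, each of the three joins in (i) equals $(t\vee H)\wedge(t\vee a_0)$.

For (ii), put $b=X(t)$ and $b'=c_1[b]$. Then $t\le(X\vee b)\wedge\ell=b'\vee a_2$, so
\[t^P\le(c_1\vee c_2)\wedge(a_0\vee b'\vee a_2)=c_2\vee(c_1\wedge(a_0\vee b')).\]
Now $c_1\wedge(a_0\vee b')\le(c_1\vee b)\wedge(a_0\vee b')=b\vee b'$. Hence $t^P\le Y\vee b$, and therefore
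\[t^P\le(Y\vee b)\wedge(t\vee a_0)=t^Y\vee b.\]
The other inequality follows by interchanging the indices $1$ and $2$.

Write $\mu(t)$ for the left side of (iii), and put $g=X\wedge Y$. Lemma~\ref{L:forms} gives
\[(t\vee d)^X=X\wedge(t\vee a_0\vee g)=t^X\vee g,\]
and likewise $(t\vee d)^Y=t^Y\vee g$. Since $g\wedge(t\vee a_0)\le t^X$, we have
\[(t^X\vee t^Y\vee g)\wedge(t\vee a_0)=t^X\vee t^Y.\]
Thus $\mu(t\vee d)=\mu(t)$. Obviously $M(t\vee d)=M(t)$, so both sides of (iii) depend only on $t\vee d$. The element $(t\vee d)\wedge a_1$ has the same join with $d$ as $t$ does, because $d\vee a_1=\ell$. We may therefore assume that $t\le a_1$. In this case $t^Y=t$, and (i) gives $\mu(t)=X(t)$. Both $a_2$ and $d$ meet $a_0\vee a_1$ in $o$, so $X(t)=(t\vee c_1)\wedge a_0=M(t)$.

From (i) and (iii) we obtain
\[M(t)\le(t\vee X(t)\vee Y(t))\wedge a_0=X(t)\vee Y(t).\]
Also, $t^X\vee M(t)=(t^X\vee t^Y)\wedge(t^X\vee a_0)\ge t^Y$, and so
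\[Y(t)\le(t\vee t^Y)\wedge a_0\le(t\vee X(t)\vee M(t))\wedge a_0=X(t)\vee M(t).\]
This proves (iv). Finally, $M\le P\vee d$ implies $M(t)\le P(t\vee d)=P(t)\vee P(d)$.
\end{proof}

\begin{lm}\label{L:exist}
If $x,y,z\in[o,a_0]$ and $z\le x\vee y$, then there is a $t$ in $[o,\ell]$ with $X(t)\le x$, $Y(t)\le y$, and $P(t)=z$.
\end{lm}

\begin{proof}
Put $t=(c_1[x]\vee c_2[y])\wedge(P\vee z)$. Observe that $c_1[x]\vee c_1=x\vee c_1$ and $c_2[y]\vee c_2=y\vee c_2$. It follows that $t\vee X\le x\vee X$ and $t\vee Y\le y\vee Y$, and that
\[t\vee P=(x\vee y\vee P)\wedge(P\vee z)=P\vee z.\]
Meet these three relations with $a_0$.
\end{proof}

In a frame of order four, two forms $H$ and $J$ can be combined into a relation from $a_0$ to $a_3$. Put
\begin{gather*}
J'=(J\vee c_3)\wedge(\ell\vee a_3),\qquad Q=(H\vee a_3)\wedge(J'\vee a_0),\\
\pr HJ(t)=(t\vee Q)\wedge(a_0\vee a_3).
\end{gather*}
In a standard frame, suppose that $H$ and $J$ correspond to the linear functions $\lambda$ and $\mu$ on $\ell$. Then $Q$ consists of the vectors $v-\lambda(v)e_0-\mu(v)e_3$ for $v$ in $\ell$, and
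\begin{equation*}\tag{$**$}
\pr HJ(t)=\{\lambda(v)e_0+\mu(v)e_3:v\in t\}.
\end{equation*}
For $e$ in $[o,a_0\vee a_3]$, write $\dom e=(e\vee a_3)\wedge a_0$ and $\ran e=(e\vee a_0)\wedge a_3$.

\begin{lm}[Pairing Lemma]\label{L:pair}
Let $H$ and $J$ be forms in a frame of order four.
\begin{enumerate}
\item[(i)] $\dom\pr HJ(t)=H(t)$ and $\ran\pr HJ(t)=c_3[J(t)]$.
\item[(ii)] If $o\le e\le\pr HJ(t)$, then $e=\pr HJ(t')$ for some $t'$ in $[o,t]$.
\end{enumerate}
\end{lm}

\begin{proof}
Since $c_3\vee a_3\ge a_0$ and $(J\vee c_3)\wedge(a_0\vee a_3)=c_3$, the element $J'$ is a complement of $a_3$ in $[o,\ell\vee a_3]$. The modular law now gives
\[Q\vee a_3=H\vee a_3,\qquad Q\vee a_0=J'\vee a_0,\qquad Q\wedge(a_0\vee a_3)=a_3\wedge a_0=o.\]
Consequently, $\dom\pr HJ(t)=(t\vee H\vee a_3)\wedge a_0=H(t)$, and
\begin{align*}
\ran\pr HJ(t)&=(t\vee J'\vee a_0)\wedge a_3=(t\vee J')\wedge a_3\\
&=(t\vee J\vee c_3)\wedge a_3=(J(t)\vee c_3)\wedge a_3.
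\end{align*}
The last step uses $(t\vee J)\wedge(a_0\vee a_3)=J(t)$. For (ii), put $t'=t\wedge(e\vee Q)$. Then $t'\vee Q=(t\vee Q)\wedge(e\vee Q)=e\vee Q$, and the meet of this element with $a_0\vee a_3$ is $e$.
\end{proof}

\section{Linked Frames}

A modular lattice is \textit{Arguesian} if, for all elements $\alpha_0,\alpha_1,\alpha_2$ and $\beta_0,\beta_1,\beta_2$,
\begin{equation*}\tag{D}
(\alpha_0\vee\beta_0)\wedge(\alpha_1\vee\beta_1)\le\alpha_2\vee\beta_2\qquad\text{implies}\qquad\gamma_{01}\le\gamma_{02}\vee\gamma_{12},
\end{equation*}
where $\gamma_{ij}=(\alpha_i\vee\alpha_j)\wedge(\beta_i\vee\beta_j)$. This condition is equivalent to J\'onsson's Arguesian identity; see \cite{j54} and \cite{gjl}.

Here is the five-point argument which shows that (D) holds in a lattice of permuting equivalence relations. If $(x,y)$ is in $\gamma_{01}$, there are points $p$ and $q$ with $x\mathrel{\alpha_0}p\mathrel{\alpha_1}y$ and $x\mathrel{\beta_0}q\mathrel{\beta_1}y$. The hypothesis of (D), applied to $(p,q)$, yields a point $z$ with $p\mathrel{\alpha_2}z\mathrel{\beta_2}q$. Then $x\mathrel{\gamma_{02}}z\mathrel{\gamma_{12}}y$.

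In this section $\Phi$ is a frame of order four and $\Psi$ is a frame of order three. Everything that belongs to $\Psi$ is marked with a bar.

\begin{df}
The frame $\Phi$ is \textit{linked} to $\Psi$ if
\[\ell\le\bar o,\qquad a_0\le\bar a_0,\qquad a_0\wedge\bar o=o.\]
The \textit{defect} of the link is the element $\delta=a_0\wedge\bar P(\bar d)$ of $[o,a_0]$.
\end{df}

By (M1), a link makes $b\mapsto b\vee\bar o$ an embedding of $[o,a_0]$ into $[\bar o,\bar a_0]$. If $\Psi$ is a standard frame in characteristic two, then $\bar d\le\bar P$, and so $\delta=o$.

\begin{lm}\label{L:link}
There is a construction, given by terms, that turns any twelve elements into a pair of linked frames $\Phi$ and $\Psi$. It leaves unchanged every linked pair in which $a_3\le\bar o$.
\end{lm}

\begin{proof}
Use Lemma~\ref{L:huhn} to make a frame $\Phi$ from seven of the elements. Join the other five with $a_1\vee a_2\vee a_3$, and use the same lemma to make them into a frame $\Psi$. Then $a_1\vee a_2\vee a_3\le\bar o$. Replace $\Phi$ by $\Phi\wedge\hat v$, where $v=a_0\wedge\bar a_0$. The last inequality still holds, and now $a_0\le\bar a_0$. Finally, replace $\Phi$ by $\Phi\vee\hat u$, where $u=a_0\wedge\bar o$. Since $\hat u\le\bar o$, both inequalities are preserved, and $(a_0\vee\hat u)\wedge\bar o=u\vee\hat u=\hat u$. For a linked pair with $a_3\le\bar o$, none of these steps changes anything.
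\end{proof}

The next theorem contains the only use of (D). It compares a parallelogram built in $\Phi$ with one built in $\Psi$.

\begin{theorem}[Comparison Theorem]\label{T:compare}
In an Arguesian lattice, let $\Phi$ be linked to $\Psi$ with defect $\delta$. For every $t$ in $[o,\ell]$,
\[P(t)\le M(t)\vee(X(t)\wedge Y(t))\vee\delta.\]
\end{theorem}

\begin{proof}
Roman numerals in this proof refer to the Parallelogram Lemma. Put
\[x=X(t),\qquad y=Y(t),\qquad z=M(t),\]
and let $\bar x,\bar y,\bar z$ be the joins of these elements with $\bar o$. By (iv), $\bar z\le\bar x\vee\bar y$. Apply Lemma~\ref{L:exist} in $\Psi$ to get an element $s$ of $[\bar o,\bar\ell]$ with
\[\bar X(s)\le\bar x,\qquad\bar Y(s)\le\bar y,\qquad\bar P(s)=\bar z.\]
By (iii) in $\Phi$ and (i) in $\Psi$,
\[(x\vee y)\wedge(t^Y\vee t^X)\le z\le\bar z\le s\vee s^{\bar P}.\]
This is the hypothesis of (D) for the triples $(x,t^Y,s)$ and $(y,t^X,s^{\bar P})$. Combine the conclusion of (D) with (ii) to obtain
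\begin{equation*}\tag{1}
t^P\le(x\vee t^Y)\wedge(y\vee t^X)\le\gamma_{02}\vee\gamma_{12},
\end{equation*}
where
\[\gamma_{02}=(x\vee s)\wedge(y\vee s^{\bar P})\qquad\text{and}\qquad\gamma_{12}=(t^Y\vee s)\wedge(t^X\vee s^{\bar P}).\]

Parts (i) and (ii), applied in $\Psi$, give
\[s\le\bar x\vee s^{\bar X},\qquad s^{\bar P}\le\bar y\vee s^{\bar X},\qquad s\le\bar y\vee s^{\bar Y},\qquad s^{\bar P}\le\bar x\vee s^{\bar Y}.\]
Since $t\le\bar o$, part (i) in $\Phi$ gives $t^X\le\bar x$ and $t^Y\le\bar y$. Both $s^{\bar X}$ and $s^{\bar Y}$ meet $\bar a_0$ in $\bar o$, so (M1) yields
\begin{align*}
\gamma_{02}&\le(\bar x\vee s^{\bar X})\wedge(\bar y\vee s^{\bar X})=(\bar x\wedge\bar y)\vee s^{\bar X},\tag{2}\\
\gamma_{12}&\le(\bar y\vee s^{\bar Y})\wedge(\bar x\vee s^{\bar Y})=(\bar x\wedge\bar y)\vee s^{\bar Y}.\tag{3}
\end{align*}

Now $P(t)\le t\vee t^P\le\bar o\vee t^P$, and $P(t)\le\bar a_0$. Use (1)--(3), and then (iii) and (v) in $\Psi$, to get
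\[P(t)\le(\bar x\wedge\bar y)\vee\bigl((s^{\bar X}\vee s^{\bar Y})\wedge\bar a_0\bigr)=(\bar x\wedge\bar y)\vee\bar M(s)\le(\bar x\wedge\bar y)\vee\bar z\vee\bar P(\bar d).\]
The map $b\mapsto b\vee\bar o$ is a lattice embedding, so $\bar x\wedge\bar y=(x\wedge y)\vee\bar o$. Since $\bar o\le\bar P(\bar d)$, it follows that $P(t)\le(x\wedge y)\vee z\vee\bar P(\bar d)$. Meet the right side with $a_0$ and apply the modular law to finish the proof.
\end{proof}

\begin{theorem}[Stability Theorem]\label{T:stable}
In an Arguesian lattice, let $\Phi$ be linked to $\Psi$ with defect $\delta$. For $t$ in $[o,\ell]$, put
\[\theta(t)=\pr MP(t)\qquad\text{and}\qquad\kappa(t)=\bigl(\pr XY(t)\vee\pr MX(t)\bigr)\wedge a_0.\]
Then $\theta(t)$ is stable modulo $\kappa(t)\vee\delta$.
\end{theorem}

\begin{proof}
Write $\theta=\theta(t)$ and $\kappa=\kappa(t)$, and put $s=\pr XY(t)\vee\pr MX(t)$. We first prove that
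\begin{equation*}\tag{1}
X(t')\wedge Y(t')\le M(t')\vee\kappa\qquad\text{for all $t'$ in $[o,t]$.}
\end{equation*}
Let $N$ be the left side of (1), and put $t''=t'\wedge(Y\vee N)$. Then
\[Y(t'')=(t'\vee Y)\wedge(Y\vee N)\wedge a_0=Y(t')\wedge N=N.\]
The elements $e'=\pr MX(t')$ and $e''=\pr XY(t'')$ are both below $s$. By the Pairing Lemma,
\[\ran e''=c_3[N]\le c_3[X(t')]=\ran e'.\]
Join with $a_0$ to obtain $e''\le e'\vee a_0$. Hence
\[e''\le s\wedge(e'\vee a_0)=e'\vee\kappa.\]
Apply $\dom$ to both sides. Since $\kappa\le a_0$, the result is $X(t'')\le M(t')\vee\kappa$. Part (iv) of the Parallelogram Lemma now gives
\[N=Y(t'')\le X(t'')\vee M(t'')\le M(t')\vee\kappa,\]
which is (1). Together with the Comparison Theorem, this shows that
\begin{equation*}\tag{2}
P(t')\le M(t')\vee\kappa\vee\delta\qquad\text{for all $t'$ in $[o,t]$.}
\end{equation*}

Given $b$ in $[o,a_0]$, put $e=\theta\wedge(b\vee a_3)$. By the Pairing Lemma, $e=\pr MP(t')$ for some $t'$ in $[o,t]$, and $M(t')=\dom e\le b$. Use $(*)$ and (2) to conclude that
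\[\theta[b]=(e\vee b)\wedge a_3\le\ran e=c_3[P(t')]\le c_3[b\vee\kappa\vee\delta].\qedhere\]
\end{proof}

\section{Example}

We now construct a linear lattice in which elements of the form $\theta(t)$ encode an unsolvable word problem. Three published results supply the skew field.
\begin{enumerate}
\item[(a)] There is a finitely presented group $G$ with unsolvable word problem that has a total order invariant under left and right multiplication (Bludov and Glass \cite{bg}).
\item[(b)] The group algebra of such an ordered group, over any field, embeds in a skew field (Mal'cev and Neumann; see \cite{neu}, \cite{c95}).
\item[(c)] Two skew fields with a common subfield can be embedded in a third by embeddings that agree on the subfield (Cohn \cite{c71}).
\end{enumerate}

Fix a group $G$ as in (a). Discard the generators that equal $1$, and adjoin the inverses of the others. This gives a presentation of $G$ as a monoid, with generators $h_1,\dots,h_m$ different from $1$ and relations $w_1=\dots=w_l=1$. No algorithm decides whether a monoid word in these generators equals $1$. Put $k=2m$.

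\begin{lm}\label{L:field}
There is a countably infinite skew field $D$ of characteristic five whose multiplicative group contains $G$, and there are elements $g_1,\dots,g_k$ of $D$, such that $g_i^2=-3$ for $i\le k$ and $h_i=g_{2i-1}g_{2i}$ for $i\le m$.
\end{lm}

\begin{proof}
Choose $g$ in the field $\F_{25}$ with $g^2=2=-3$. Then $g^5=-g$. Let $E$ be the skew field of Laurent series in $x$ over $\F_{25}$, with the rule $x\lambda=\lambda^5x$. The element
\[g'=(1+x)g(1+x)^{-1}=g(1-x)(1+x)^{-1}\]
is also a square root of $-3$, and $gg'=2(1-x)(1+x)^{-1}$ is transcendental over $\F_5$.

By (b), the group algebra $\F_5[G]$ lies in a skew field $D_0$. An ordered group is torsion-free, so each $h_i$ is transcendental over $\F_5$. For $i=1,\dots,m$, use (c) to embed $D_{i-1}$ and $E$ in a skew field $D_i$, identifying $\F_5(h_i)$ with $\F_5(gg')$ so that $h_i=gg'$. Let $g_{2i-1}$ and $g_{2i}$ be the images of $g$ and $g'$. Take $D$ to be the skew subfield of $D_m$ generated by $g_1,\dots,g_k$.
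\end{proof}

Let $V$ be the left vector space over $D$ with basis $e_0,\dots,e_{2k+3}$. Let $K$ be the hyperplane of vectors $v$ whose coordinate $v_0$ is zero. Let $B$ be a countably infinite vector space over $\Z_2$, and choose any bijection $f$ from $D$ to $B$. Put
\[S=V\times B\times B,\qquad\pi(v,b_1,b_2)=(f(v_0),b_1,b_2).\]
The map $\pi$ takes $S$ onto $B^3$. It connects the quotient $V/K$ with the first factor of $B^3$, although $f$ is not additive.

Identify $B^3$ with $\Z_2^3\otimes B$. For each subspace $U$ of $V$ and each subgroup $W$ of $\Z_2^3$, define equivalence relations on $S$ by
\begin{align*}
\alpha_U&=\{((v,b_1,b_2),(v',b_1,b_2)):v-v'\in U\},\\
\beta_W&=\{(p,q):\pi(p)-\pi(q)\in W\otimes B\}.
\end{align*}

\begin{theorem}\label{T:linear}
The relations $\alpha_U$ and $\beta_W$ form a lattice $\LL$ of pairwise permuting equivalence relations on $S$. The maps $U\mapsto\alpha_U$ and $W\mapsto\beta_W$ are lattice embeddings into $\LL$.
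\end{theorem}

\begin{proof}
Each of the two maps is injective, takes intersections to intersections, and takes sums to relational compositions. For the second map this uses the surjectivity of $\pi$. Put $L_0=\Z_2\times\{0\}\times\{0\}$. Since $f$ is a bijection,
\begin{equation*}\tag{1}
\alpha_K=\beta_0\qquad\text{and}\qquad\alpha_V=\beta_{L_0}.
\end{equation*}
Consider a mixed pair $\alpha_U$ and $\beta_W$. Since $\alpha_K\subseteq\beta_W$,
\[\alpha_U\circ\beta_W=\alpha_U\circ\alpha_K\circ\beta_W=\alpha_{U+K}\circ\beta_W.\]
The subspace $U+K$ is either $K$ or $V$, so by (1) this composition is $\beta_W$ or $\beta_{W+L_0}$. In particular it is symmetric, and the two relations permute. Similarly,
\[\alpha_U\cap\beta_W=\alpha_U\cap\alpha_V\cap\beta_W=\alpha_U\cap\beta_{L_0\cap W},\]
which by (1) is $\alpha_{U\cap K}$ or $\alpha_U$.
\end{proof}

Identify $U$ with $\alpha_U$ and $W$ with $\beta_W$. Let $\Phi$ be the standard frame on $e_0,\dots,e_3$, and let $\Psi$ be the standard frame of $\Z_2^3$. For $i=1,\dots,k$, put
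\[\rho_i=(1-g_i)/2\qquad\text{and}\qquad t_i=D(e_1+\rho_ie_2).\]

\begin{lm}\label{L:values}
The following hold in $\LL$.
\begin{enumerate}
\item[(i)] The frame $\Phi$ is linked to $\Psi$ with defect $o$, and $a_3\le\bar o$.
\item[(ii)] $\kappa(t_i)=o$ and $\theta(t_i)=D(e_0-g_ie_3)$ for each $i$.
\item[(iii)] The entries of $\Phi$ and $\Psi$ and the elements $t_i$ all belong to a sublattice generated by nine elements.
\end{enumerate}
\end{lm}

\begin{proof}
Equation (1) in the preceding proof says that $\bar o=K$ and $\bar a_0=V$. So the frames are linked, and $a_3\le\bar o$. The defect is $o$ because $\Psi$ is standard in characteristic two.

For (ii), omit the index $i$. We have $\rho^2-\rho+1=(g^2+3)/4=0$, so $\rho(1-\rho)=1$ and $\rho(1+\rho)=2\rho-1=-g$. Formula $(**)$ gives
\begin{align*}
\pr XY(t)&=D(e_0+\rho e_3),\\
\pr MX(t)&=D((1-\rho)e_0+e_3)=D(e_0+\rho e_3),\\
\pr MP(t)&=D((1-\rho)e_0+(1+\rho)e_3)=D(e_0-ge_3).
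\end{align*}
The first two subspaces coincide, and they meet $De_0$ trivially because $\rho\ne0$.

For (iii), use the theorem of Gelfand and Ponomarev \cite{gp} that the subspace lattice of a vector space of finite dimension at least three over a prime field is generated by four elements. Thus four elements generate all subgroups of $\Z_2^3$. Four more generate all subspaces of $V$ that are spanned by vectors with coordinates in $\F_5$. As the ninth generator take
\[Z=\sum_{i=1}^kD(e_{2i+2}+\rho_ie_{2i+3}).\]
The meet of $Z$ with $De_{2i+2}+De_{2i+3}$ is its $i$th summand. Join this summand with $D(e_1-e_{2i+2})+D(e_2-e_{2i+3})$, and meet the result with $De_1+De_2$, to obtain $t_i$.
\end{proof}

\section{An Unsolvability Theorem}

For a monoid word $w$ in the generators $h_1,\dots,h_m$, let $\tilde w$ be the word in $k$ letters $y_1,\dots,y_k$ obtained by replacing each $h_i$ with $y_{2i-1}y_{2i}$. By Lemma~\ref{L:field}, the value of $\tilde w$ at $(g_1,\dots,g_k)$ is the element of $G$ represented by $w$.

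Starting from nine arbitrary elements of a lattice, perform the following steps. Each of them is given by fixed terms.
\begin{enumerate}
\item[(1)] By Lemma~\ref{L:values}(iii), there are $12+k$ terms that express the entries of the two frames in $\LL$, and the elements $t_1,\dots,t_k$, through nine generators. Evaluate these terms at the given elements.
\item[(2)] Apply the construction of Lemma~\ref{L:link} to the first twelve values, and call the outputs $\Phi$ and $\Psi$.
\item[(3)] If $z_1,\dots,z_k$ are the remaining values, put
\[t_i=(z_i\vee o)\wedge\ell,\qquad s_i=\theta(t_i),\qquad u=\delta\vee\kappa(t_1)\vee\dots\vee\kappa(t_k),\]
where $o=a_0\wedge a_1$, $\ell$, $\delta$, $\theta$, and $\kappa$ are computed from $\Phi$ and $\Psi$.
\item[(4)] Apply the construction of the Presentation Theorem, for the words $\tilde w_1,\dots,\tilde w_l$, to $\Phi$, $u$, and $s_1,\dots,s_k$. Call the outputs $\Phi^*$ and $r=(r_1,\dots,r_k)$.
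\end{enumerate}
Let $\varepsilon_w$ be the equation $\tilde w(r)=c_3^*$, in which the product is that of $\Phi^*$. It is a lattice identity in nine variables, and it can be computed from $w$.

\begin{theorem}[Translation Theorem]\label{T:translate}
For every monoid word $w$ in $h_1,\dots,h_m$, the following conditions are equivalent.
\begin{enumerate}
\item[(i)] $w=1$ in $G$.
\item[(ii)] The identity $\varepsilon_w$ holds in every Arguesian lattice.
\item[(iii)] The identity $\varepsilon_w$ holds in every linear lattice.
\item[(iv)] The identity $\varepsilon_w$ holds in $\LL$.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume (i), and perform steps (1)--(4) on nine elements of an Arguesian lattice. By Lemma~\ref{L:link}, $\Phi$ and $\Psi$ are linked frames. By the Stability Theorem, each $s_i$ is stable modulo $\kappa(t_i)\vee\delta$, and hence modulo $u$. The Presentation Theorem therefore applies, and each $\tilde w_j(r)$ is the identity element of the monoid $R(\Phi^*)$. It follows that the assignment $h_i\mapsto r_{2i-1}\cdot r_{2i}$ extends to a monoid homomorphism from $G$ to $R(\Phi^*)$. Since $w=1$ in $G$, we get $\tilde w(r)=c_3^*$. This proves (ii).

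Linear lattices are Arguesian, so (ii) implies (iii). By Theorem~\ref{T:linear}, (iii) implies (iv).

Assume (iv), and perform the four steps on the nine generators in $\LL$. Step (1) returns the frames and the elements $t_i$ of the preceding section. By Lemma~\ref{L:values}, step (2) changes nothing, and step (3) gives $u=o$ and $s_i=D(e_0-g_ie_3)$. The map $g\mapsto D(e_0-ge_3)$ is an isomorphism from the multiplicative monoid of $D$ onto $R(\Phi)$. Hence $\tilde w_j(s)=c_3$ for each $j$, and step (4) changes nothing either. The identity $\varepsilon_w$ now says that $\tilde w(g_1,\dots,g_k)=1$ in $D$. Thus $w=1$ in $G$.
\end{proof}

\begin{theorem}[Unsolvability Theorem]
Let $\mathcal K$ be any class of Arguesian lattices that contains $\LL$. No algorithm decides whether a lattice identity in nine variables holds in $\mathcal K$.
\end{theorem}

\begin{proof}
By the Translation Theorem, $\varepsilon_w$ holds in $\mathcal K$ if and only if $w=1$ in $G$. Such an algorithm would therefore solve the word problem for $G$.
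\end{proof}

\begin{cor}
For every $n\ge9$, the free linear lattice and the free Arguesian lattice on $n$ generators have unsolvable word problems. So does the free lattice on $n$ generators in any variety of Arguesian lattices that contains all linear lattices.
\end{cor}

Free modular lattices on at most three generators are finite, so the word problems are solvable in that range. The cases of four to eight generators are not settled here.

\begin{thebibliography}{99}

\bibitem{ag} H. Andr\'eka and S. Givant, \textit{Coset relation algebras}, Algebra Universalis \textbf{79} (2018), article 28.

\bibitem{art} B. Artmann, \textit{On coordinates in modular lattices with a homogeneous basis}, Illinois J. Math. \textbf{12} (1968), 626--648.

\bibitem{bg} V. V. Bludov and A. M. W. Glass, \textit{A finitely presented orderable group with insoluble word problem}, Bull. London Math. Soc. \textbf{44} (2012), 85--98.

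\bibitem{c71} P. M. Cohn, \textit{The embedding of firs in skew fields}, Proc. London Math. Soc. (3) \textbf{23} (1971), 193--213.

\bibitem{c95} P. M. Cohn, \textit{Skew Fields: Theory of General Division Rings}, Cambridge University Press, 1995.

\bibitem{fmr} D. Finberg, M. Mainetti, and G.-C. Rota, \textit{The logic of commuting equivalence relations}, in: Logic and Algebra, Lecture Notes in Pure and Appl. Math. 180, Dekker, 1996, 69--96.

\bibitem{f79} R. Freese, \textit{The variety of modular lattices is not generated by its finite members}, Trans. Amer. Math. Soc. \textbf{255} (1979), 277--300.

\bibitem{f80} R. Freese, \textit{Free modular lattices}, Trans. Amer. Math. Soc. \textbf{261} (1980), 81--91.

\bibitem{fl} R. Freese and P. Lipparini, \textit{Finitely based congruence varieties}, Algebra Universalis \textbf{85} (2024), article 11.

\bibitem{gp} I. M. Gelfand and V. A. Ponomarev, \textit{Problems of linear algebra and classification of quadruples of subspaces in a finite-dimensional vector space}, in: Hilbert Space Operators and Operator Algebras, Colloq. Math. Soc. J\'anos Bolyai 5, North-Holland, 1972, 163--237.

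\bibitem{gr} G. Gr\"atzer, \textit{Lattice Theory: Foundation}, Birkh\"auser, 2011.

\bibitem{gjl} G. Gr\"atzer, B. J\'onsson, and H. Lakser, \textit{The amalgamation property in equational classes of modular lattices}, Pacific J. Math. \textbf{45} (1973), 507--524.

\bibitem{h85} M. Haiman, \textit{Proof theory for linear lattices}, Adv. Math. \textbf{58} (1985), 209--242.

\bibitem{h91} M. Haiman, \textit{Arguesian lattices which are not type-1}, Algebra Universalis \textbf{28} (1991), 128--137.

\bibitem{hd} M. Hall and R. P. Dilworth, \textit{The imbedding problem for modular lattices}, Ann. of Math. (2) \textbf{45} (1944), 450--456.

\bibitem{he83} C. Herrmann, \textit{On the word problem for the modular lattice with four free generators}, Math. Ann. \textbf{265} (1983), 513--527.

\bibitem{he25} C. Herrmann, \textit{Some remarks on lattices of equivalences}, arXiv:2507.20605 (2025).

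\bibitem{hh} C. Herrmann and A. P. Huhn, \textit{Zum Wortproblem f\"ur freie Untermodulverb\"ande}, Arch. Math. \textbf{26} (1975), 449--453.

\bibitem{huhn} A. P. Huhn, \textit{Schwach distributive Verb\"ande I}, Acta Sci. Math. (Szeged) \textbf{33} (1972), 297--305.

\bibitem{hu} G. Hutchinson, \textit{Recursively unsolvable word problems of modular lattices and diagram-chasing}, J. Algebra \textbf{26} (1973), 385--399.\bibitem{hc} G. Hutchinson and G. Cz\'edli, \textit{A test for identities satisfied in lattices of submodules}, Algebra Universalis \textbf{8} (1978), 269--309.

\bibitem{j53} B. J\'onsson, \textit{On the representation of lattices}, Math. Scand. \textbf{1} (1953), 193--206.

\bibitem{j54} B. J\'onsson, \textit{Modular lattices and Desargues' theorem}, Math. Scand. \textbf{2} (1954), 295--314.

\bibitem{li} L. Lipshitz, \textit{The undecidability of the word problems for projective geometries and modular lattices}, Trans. Amer. Math. Soc. \textbf{193} (1974), 171--180.

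\bibitem{mac} A. Macintyre, \textit{The word problem for division rings}, J. Symbolic Logic \textbf{38} (1973), 428--436.

\bibitem{neu} B. H. Neumann, \textit{On ordered division rings}, Trans. Amer. Math. Soc. \textbf{66} (1949), 202--252.

\bibitem{vn} J. von Neumann, \textit{Continuous Geometry}, Princeton University Press, 1960.

\bibitem{wh} P. M. Whitman, \textit{Free lattices}, Ann. of Math. (2) \textbf{42} (1941), 325--330.

\bibitem{wo} D. R. Worley, \textit{A survey of lattice properties: modular, Arguesian, linear, and distributive}, arXiv:2403.19677 (2024).

\end{thebibliography}

\end{document}
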